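\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\DD}{\mathscr D}
\newcommand{\LL}{\mathscr L}
\newcommand{\OO}{\mathscr O}
\newcommand{\KK}{\mathscr K}
\newcommand{\Az}{\mathscr A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\QZ}{\mathbb Q_\ell/\mathbb Z_\ell}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ord}{ord}
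\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\divi}{div}

\begin{document}
\pagestyle{plain}
\title{Reduced Whitehead groups over function fields of henselian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be an excellent strictly henselian local domain which is not a field, and let $F$ be the function field of a three-dimensional integral scheme, proper and dominant over $T$. Let $A$ be a central simple $F$-algebra of index invertible in $T$. We show that $SK_1(A)$ is trivial, and that $\lambda\in F^*$ is a reduced norm from $A$ if and only if $(\lambda)\cup[A]=0$. In particular, Suslin's conjecture on $SK_1$ in cohomological dimension three holds for all algebras over $\C((x,y,z))$, over function fields of curves over $\C((x,y))$, and over function fields of surfaces over $\C((t))$.
\end{abstract}

\maketitle

\section{Introduction}

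Let $F$ be an infinite field and $G$ a connected linear algebraic group over $F$. The points of $G(F)$ which can be joined to the identity by a rational map $\A^1_F\dashrightarrow G$ form a normal subgroup $RG(F)$. When $G$ is simple, simply connected and isotropic, $RG(F)$ is the subgroup $G(F)^+$ generated by the unipotent radicals of the parabolic $F$-subgroups. The Kneser--Tits problem asks for which $G$ and $F$ the Whitehead group $G(F)/G(F)^+$ is trivial (cf.\ \cite{Gi}).

Let $A$ be a central simple $F$-algebra. For $G=SL_m(A)$ with $m\geq2$, the Whitehead group is the \emph{reduced Whitehead group}
$$SK_1(A)=\ker\big(\Nrd:K_1(A)\to F^*\big).$$
If $A$ has a unitary involution $\tau$, the corresponding group for the outer forms is the \emph{reduced unitary Whitehead group} $SK_1U(A,\tau)=\Sigma'_\tau/\Sigma_\tau$. Here $\Sigma'_\tau$ consists of the units of $A$ whose reduced norm is fixed by $\tau$, and $\Sigma_\tau$ is generated by the units fixed by $\tau$.

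The group $SK_1(A)$ is trivial if the index of $A$ is square-free \cite{Wa}, or if $F$ has cohomological dimension at most $2$ (\cite{Ya}, \cite{Su85}). Platonov \cite{Pl} showed that it can be nontrivial, and there are examples in cohomological dimension $4$. Suslin \cite{Su91} conjectured that it is trivial in cohomological dimension $3$. (His other conjecture, on the generic nontriviality of $SK_1$, was recently proved by Baek and Merkurjev \cite{BM}.) The conjecture in dimension $3$ is known for algebras of degree $4$ by work of Rost and Merkurjev (\cite[\S17]{KMRT}, \cite{Me}), for tame algebras over certain henselian valued fields \cite{So}, and over two-dimensional local fields (cf.\ \cite{Ma}). For function fields one has the following results.

\begin{theorem}\label{known}
Let $F$ be the function field of a curve over a $p$-adic field and $A$ a central simple $F$-algebra of index $n$ prime to $p$.

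i) \emph{(Bhaskhar \cite{Bh})} If the period of $A$ is an odd prime $\ell$ and $\mu_{\ell^2}\subset F$, then $SK_1(A)$ is trivial.

ii) \emph{(Pei \cite{Pei})} If the period of $A$ is $2$ and $\tau$ is a unitary involution on $A$, then $SK_1U(A,\tau)$ is trivial.

iii) \emph{(Parimala--Preeti--Suresh \cite{PPS})} If $\lambda\in F^*$ and $(\lambda)\cup[A]=0$ in $H^3(F,\mu_n^{\otimes2})$, then $\lambda$ is a reduced norm from $A$.
\end{theorem}

These results are proved by patching on a two-dimensional model of $F$. In this paper we treat fields of cohomological dimension $3$ whose models are three-dimensional, with no restriction on the size of the period or of the index.

\begin{theorem}[cf.\ Theorem \ref{main}]\label{intro}
Let $T$ be an excellent strictly henselian local domain which is not a field. Let $F$ be a finitely generated extension of the field of fractions of $T$, of transcendence degree $3-\dim T$. Let $A$ be a central simple $F$-algebra whose index $n$ is invertible in $T$. Then the sequence
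$$1\longrightarrow K_1(A)\xrightarrow{\ \Nrd\ }F^*\xrightarrow{\ \cup[A]\ }H^3(F,\mu_n^{\otimes2})$$
is exact. In particular $SK_1(A)$ is trivial.
\end{theorem}

The theorem applies to every central simple algebra over the following fields:

i) finite extensions of $\C((x,y,z))$, and fields of meromorphic functions on irreducible three-dimensional complex analytic germs;

ii) function fields of curves over $\C((x,y))$;

iii) function fields of surfaces over $\C((t))$.

\noindent It also applies to algebras of index prime to $p$ over function fields of surfaces over the maximal unramified extension of $\Q_p$. As consequences, the Kneser--Tits problem has a positive answer for $SL_m(A)$, and $SK_1U(A,\tau)$ is killed by $2$ and is trivial in odd index (Corollary \ref{unitary}).

We do not prove Suslin's conjecture for arbitrary fields of cohomological dimension $3$. In particular, our argument does not cover the case where $T$ is a field. Nor do we decide whether $SK_1U(A,\tau)$ is trivial in even index.

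The proof has two steps. The first, in Sections \ref{sec3} and \ref{sec4}, shows that each element of $SK_1(A)$ is represented by a matrix congruent to $1$ along the closed fibre and the ramification divisor of a model $\XX$. The entries of this matrix are functions on an affine bundle over $\XX$. The tool is the fibre of the map from $K$-theory to its localization at topological $K$-theory. For division algebras, comparisons of this kind appear in \cite{KL} and \cite{An}, and the same fibre is studied over global fields in \cite{Ma}.

The second step is a global form of Platonov's congruence theorem. In Section \ref{sec5} we choose a rational section of the affine bundle with very mild poles. It gives a matrix $g$ over $A$ such that the zeros of
$$1+u\big(\Nrd(1+s(g-1))-1\big)$$
split $A$, \'etale locally in the parameters $s$ and $u$. This uses Artin's argument for the vanishing of the Brauer group of a scheme with one-dimensional closed fibre \cite{Gr}, and Saltman's way of killing ramification by extracting a root \cite{Sa}. In Section \ref{sec6} we deduce that $g$ is trivial in $K_1(A)$, using the rigidity method of Suslin and Gabber (\cite{Su83}, \cite{Ga}, \cite{SV}) and the fact that the affine plane has no abelian covers of degree prime to the characteristic. Section \ref{sec7} combines the two steps.

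\section{Preliminaries}\label{sec2}

Throughout, $T$ is an excellent strictly henselian local domain which is not a field, $k$ is its residue field, and $\ell$ is a prime invertible in $T$. Thus $k$ is separably closed and $T$ contains all roots of unity of $\ell$-power order. A \emph{field of dimension $e$ over $T$} is a finitely generated extension $E$ of the field of fractions of $T/\mathfrak p$, for some prime $\mathfrak p$, such that $\dim T/\mathfrak p+\trdeg E=e$. If $P$ is a point of a proper $T$-scheme, then its residue field has dimension $\dim\overline{\{P\}}$ over $T$ \cite[5.6.5]{EGA}.

\begin{lemma}\label{dim}
Let $E$ be a field of dimension $e$ over $T$.

i) $\cd_\ell E\leq e$.

ii) If $e\leq2$, then period and index agree for central simple $E$-algebras of $\ell$-power period.
\end{lemma}

\begin{proof}
The field of fractions of $T/\mathfrak p$ has $\ell$-cohomological dimension at most $\dim T/\mathfrak p$ by Gabber's affine Lefschetz theorem \cite[Exp.~XV]{ILO}. This gives i), and hence ii) for $e\leq1$. For $e=2$, statement ii) is proved in \cite{dJ}, \cite[\S5]{HHK} and \cite[Theorem 2.1]{COP} when $\dim T/\mathfrak p$ is $0$, $1$ and $2$ respectively.
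\end{proof}

\begin{lemma}\label{model}
Let $F$ be as in Theorem \ref{intro} and let $A$ be a central simple $F$-algebra whose index divides a power $n$ of $\ell$. After replacing $F$ by a finite extension of degree prime to $\ell$, there exist

i) a regular integral scheme $\XX$, projective over $T$, with function field $F$;

ii) a strict normal crossings divisor $\Delta=\Delta_1\cup\dots\cup\Delta_m$ on $\XX$ containing the closed fibre $X_0$;

iii) units $a_j,b_j$ on $\XX\setminus\Delta$ such that $[A]=\sum_j(a_j,b_j)_n$.
\end{lemma}

\begin{proof}
By \cite{MS}, $[A]$ is a sum of symbols $(a_j,b_j)_n$. Choose a projective model of $F$ over $T$, and a proper closed subset of it which contains the closed fibre and outside which the $a_j,b_j$ are units. By \cite[Theorem 1.2.5]{Te} there is a projective alteration with regular source, of degree a power of the characteristic exponent of $k$, under which this subset pulls back to a strict normal crossings divisor.
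\end{proof}

We have $\dim\XX=3$, and $\dim X_0\leq2$ because $T$ is not a field. Since $T$ is henselian, $X_0$ is connected. Each $\Delta_i$ meets $X_0$, so $\Delta$ is connected.

We recall some facts on $K_1$. Let $A$ be a central simple algebra of index dividing $n$ over a field $K$. The groups $SK_1(A)$ and $K^*/\Nrd(A^*)$ depend only on $[A]$, are killed by $n$, and are the direct sums of the corresponding groups for the primary components of $A$. They inject into the corresponding groups over any finite extension of degree prime to $n$. Norms from finite splitting fields of $A$ are reduced norms (cf.\ \cite[\S\S22--23]{Dr}).

For a smooth $K$-scheme $V$, let $\KK(V)$ be the group of sections of the Zariski sheaf associated with $U\mapsto K_1(A\otimes_K\OO(U))$. It is contravariant in $V$, compatibly with the reduced norm. By the Gersten resolution (\cite[\S7]{Qu}, \cite{PS}),
\begin{equation}\label{gersten}
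\KK(V)=\{c\in K_1(A\otimes K(V)) : \Nrd(c)\in\OO(V)^*\},
\end{equation}
where $K(V)$ is the ring of rational functions on $V$. Suppose that $V$ is a curve with regular completion $\overline V$, that $c\in\KK(V)$ has reduced norm $1$, and that $\phi\in K(V)^*$ is a unit at the points of $\overline V\setminus V$. The transfers of the residues of $c\cdot\phi\in K_2(A\otimes K(V))$ on $\overline V$ add up to zero. This gives the reciprocity law
\begin{equation}\label{recip}
\prod_{P\in V}N_{K(P)/K}\big(c(P)\big)^{\ord_P\phi}=1\quad\text{in }SK_1(A).
\end{equation}

\section{Fields of cohomological dimension at most three}\label{sec3}

Let $L_1$ be Bousfield localization with respect to $\ell$-local complex $K$-theory. For a spectrum $\mathbf E$, let $\Phi\mathbf E$ be the fibre of $\mathbf E_{(\ell)}\to L_1\mathbf E$. This localization is smashing and is a rational equivalence \cite{Bo}. Hence $\Phi$ preserves fibre sequences and direct sums, its values have $\ell$-primary torsion homotopy groups, and it takes equivalences modulo $\ell$ to equivalences.

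For a ring $B$, let $K(B)$ be its nonconnective $K$-theory spectrum, and put
$$\Phi_j(B)=\pi_j\Phi K(B),\qquad\widehat K_j(B)=\pi_j\big(L_1K(B);\QZ\big).$$
Let $\rho_j:K_j(B;\QZ)\to\widehat K_j(B)$ be the natural map. As $\Phi K(B)$ is torsion, there are exact sequences
\begin{equation}\label{phi}
0\to\operatorname{coker}\rho_{j+2}\to\Phi_j(B)\to\ker\rho_{j+1}\to0.
\end{equation}
Up to sign, the map $\Phi_j(B)\to K_j(B)_{(\ell)}$ is the second map of \eqref{phi} followed by the Bockstein.

Let $E$ be a field of characteristic different from $\ell$ with $\cd_\ell E<\infty$, and let $B$ be a central simple $E$-algebra. We use three known results.

(a) The presheaf $E'\mapsto L_1K(B\otimes E')$ satisfies \'etale hyperdescent (\cite{Th}, \cite[Theorem 7.14]{CM}). By Morita equivalence its homotopy sheaves do not depend on $B$. So there is a spectral sequence
$$H^s(E,\QZ(i))\Longrightarrow\widehat K_{2i-s}(B).$$
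It is natural in $E$ and compatible with products by $K_*(E)$, and transfers induce corestriction on it.

(b) If $B=E$, then $\rho_j$ is bijective for $j\geq\max(\cd_\ell E-1,0)$. This is the Quillen--Lichtenbaum theorem (cf.\ \cite{RO}).

(c) In the descent spectral sequence with integral coefficients, the differential $H^0(E,\Z)\to H^2(E,\mathbb G_m)$ sends $1$ to $\pm[B]$ (\cite{An}, cf.\ \cite{KL}). Hence the rank of an element of $\pi_0L_1K(B)$, computed over a separable closure, is divisible in $\Z_{(\ell)}$ by the period of $B$.

\smallskip
If $\cd_\ell E\leq3$, then (a) gives an exact sequence
\begin{equation}\label{k2}
0\to H^2(E,\QZ(2))\to\widehat K_2(B)\to H^0(E,\QZ(1)).
\end{equation}
The last map is restriction to a separable closure. So its composite with $\rho_2$ is the Bockstein $K_2(B;\QZ)\to K_1(B)\{\ell\}$ followed by the reduced norm. In particular $\rho_2$ induces a map
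\begin{equation}\label{k2b}
K_2(B)\otimes\QZ\to H^2(E,\QZ(2)).
\end{equation}
By (b), this map is bijective for $B=E$, so its target is divisible. The map $K(E)\to K(B)$ induces multiplication by $\deg B$ on the target. Therefore \eqref{k2b} is surjective for every $B$.

\begin{lemma}\label{low}
Suppose that $E$ contains all roots of unity of $\ell$-power order.

i) If $\cd_\ell E\leq1$, then $\Phi_j(B)=0$ for all $j\geq-1$.

ii) If $\cd_\ell E\leq2$, then $\Phi_0(B)=\Phi_1(B)=0$.

iii) If $\cd_\ell E\leq2$ and the period and the index of $B$ have the same $\ell$-part, then $\Phi_{-1}(B)=0$.
\end{lemma}

\begin{proof}
We may assume that $B$ is a division algebra. Both composites of the natural maps between $K(E)$ and $K(B)$ are multiplication by $\dim_EB$. In case i) this number is prime to $\ell$, and the assertion follows from (b) and \eqref{phi}.

Let $\cd_\ell E\leq2$. The groups $H^s(E,\QZ(i))$ are divisible: for $s=0$ by the hypothesis on roots of unity, for $s=1$ by Kummer theory, and for $s=2$ because $\cd_\ell E\leq2$. The spectral sequence in (a) degenerates, so $\widehat K_j(B)$ is divisible. The cokernel of $\widehat K_j(E)\to\widehat K_j(B)$ has finite exponent, hence is zero. By (b), $\rho_j$ is surjective for all $j\geq1$. By \eqref{phi}, it remains to show that $\rho_2$ and $\rho_1$ are injective, and that $\rho_0$ is injective in case iii).

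The map $\Nrd:K_1(B)\to E^*$ is bijective after localization at $\ell$ (\cite[Theorem 24.8]{Su85}, \cite{Ya}). Let $E'/E$ be a finite Galois splitting field of $B$ with group $G$. The transfer $K_j(E')=K_j(B\otimes E')\to K_j(B)$ is $G$-invariant and has cokernel of finite exponent. So it induces a surjection
$$t_j:(K_j(E')\otimes\QZ)_G\to K_j(B)\otimes\QZ.$$

By the injectivity of $\Nrd$, the kernel of $\rho_2$ lies in $K_2(B)\otimes\QZ$. The composite of $t_2$ with \eqref{k2b} is the corestriction $H^2(E',\QZ(2))_G\to H^2(E,\QZ(2))$. This is bijective since $\cd_\ell E\leq2$ \cite[3.3.11]{NSW}. Hence $\rho_2$ is injective.

We have $K_1(B;\QZ)=K_1(B)\otimes\QZ$ and $\widehat K_1(B)=E^*\otimes\QZ$. The composite $\rho_1t_1$ is induced by the norm of $E'/E$. Hence $\rho_1=\Nrd\otimes1$, which is bijective.

An element of $\ker\rho_0$ is represented by an element $y\in K_0(B)\otimes\Q$ lying in the image of $\pi_0L_1K(B)$. In case iii), (c) shows that the rank of $y$ is divisible in $\Z_{(\ell)}$ by the index of $B$. Thus $y\in K_0(B)_{(\ell)}$, and $\rho_0$ is injective.
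\end{proof}

\begin{lemma}\label{three}
Let $F$ be a field of characteristic different from $\ell$ with $\cd_\ell F\leq3$, containing all roots of unity of $\ell$-power order. Let $A$ be a central simple $F$-algebra whose degree $d$ is a power of $\ell$.

i) $SK_1(A)$ is contained in the image of $\Phi_1(A)\to K_1(A)_{(\ell)}$.

ii) Let $\lambda\in F^*$ with $(\lambda)\cup[A]=0$, and let $[\lambda]\in K_1(A)$ be the class of the scalar $\lambda$. Then $[\lambda]\otimes\frac1d$ lies in the image of $\Phi_0(A)\to K_1(A;\QZ)$.
\end{lemma}

\begin{proof}
An element $x\in SK_1(A)$ is $\ell$-primary torsion, so it is the Bockstein of some $\tilde x\in K_2(A;\QZ)$. Since $\Nrd(x)=1$, \eqref{k2} shows that $\rho_2(\tilde x)\in H^2(F,\QZ(2))$. As \eqref{k2b} is surjective, we may change $\tilde x$ by an element of $K_2(A)\otimes\QZ$ so that $\rho_2(\tilde x)=0$. Now i) follows from \eqref{phi}.

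Let $\epsilon\in K_0(A)\otimes\QZ$ be the class of the free module of rank one, tensored with $\frac1d$. It vanishes over every splitting field of $A$. Hence $\rho_0(\epsilon)$ is an element $\beta$ of $H^2(F,\QZ(1))\subset\widehat K_0(A)$, and $\beta$ vanishes over the function field of the Severi--Brauer variety of $A$. By Amitsur's theorem, $\beta$ is a multiple of $[A]$. The element $[\lambda]\otimes\frac1d$ is the product of $\lambda\in K_1(F)$ with $\epsilon$. So its image in $\widehat K_1(A)$ is the image of $\pm(\lambda)\cup\beta\in H^3(F,\QZ(2))$, which is zero. Now ii) follows from \eqref{phi}.
\end{proof}

\section{Choice of an order}\label{sec4}

In Sections \ref{sec4}--\ref{sec6}, we fix $F$, $A$, $n$, $\XX$, $\Delta$, $a_j$ and $b_j$ as in Lemma \ref{model}.

Let $\pi:\YY\to\XX$ be the stack obtained by extracting $n$-th roots of $\Delta_1,\dots,\Delta_m$. If $r_1,\dots,r_c$ are local equations of the components of $\Delta$ through a point, then near that point
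$$\YY=\big[\Spec\OO_\XX[t_1,\dots,t_c]/(t_i^n-r_i)\ \big/\ \mu_n^c\big].$$
Let $\YY_i$ be the reduced preimage of $\Delta_i$. For $S\subset\{1,\dots,m\}$, put $\YY_S=\bigcap_{i\in S}\YY_i$, with $\YY_\emptyset=\YY$. These stacks are regular. The functor $\pi_*$ is exact on quasi-coherent sheaves and commutes with base change.

The divisors of $a_j$ and $b_j$ on $\YY$ are divisible by $n$. So these functions define $\mu_n$-torsors on $\YY$, and each symbol algebra $(a_j,b_j)_n$ extends to an Azumaya algebra on $\YY$. Let $\Az$ be the tensor product of these algebras with the endomorphism algebra of the vector bundle
$$\bigoplus_{0\leq e_1,\dots,e_m<n}\OO_\YY(e_1\YY_1+\dots+e_m\YY_m).$$
We replace $A$ by the generic fibre of $\Az$, which has the same Brauer class. Its degree $d$ is a power of $\ell$. Put $\DD_S=\pi_*(\Az|_{\YY_S})$ and $\DD=\DD_\emptyset$. These are coherent sheaves of algebras on $\XX$, and $\DD$ is an order in $A$ (cf.\ \cite{CI}).

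By \cite{Jo}, there is an affine scheme $J=\Spec O$ with a morphism $J\to\XX$ which is a torsor under a vector bundle. The ring $O$ is a regular domain. Let $I_0\subset O$ be the ideal of the preimage of $\Delta$; this preimage is reduced and connected. Put
$$\Lambda_S=\Gamma(\YY_S\times_\XX J,\Az),\qquad\Lambda=\Lambda_\emptyset,\qquad I=\bigcap_i\ker(\Lambda\to\Lambda_{\{i\}}).$$
We note the following properties.

i) The rings $\Lambda_S$ are finite over $O$ and have finite global dimension. Indeed, every character of every stabilizer group of $\YY$ occurs in the vector bundle above. So $\Az$ is a projective generator of the category of quasi-coherent $\Az$-modules on the regular stack $\YY_S\times_\XX J$, and this category is equivalent to that of $\Lambda_S$-modules.

ii) $I^n\subset I_0\Lambda$.

iii) If $g\in M_N(\Lambda)$ and $g\equiv1\bmod I$, then $\Nrd(1+s(g-1))\in1+sI_0[s]$. This is seen by computing the reduced norm in the Azumaya algebra $\Az$.

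We write $J(F)$ for the set of sections of $J\to\XX$ over the generic point. Each $\sigma\in J(F)$ gives ring homomorphisms $O\to F$ and $\Lambda\to A$, written $c\mapsto c(\sigma)$.

Let $K(\DD_S)$ be the $K$-theory spectrum of coherent $\DD_S$-modules, and let $\Phi_j(\DD_S)=\pi_j\Phi K(\DD_S)$. By property i) and Quillen's homotopy theorem \cite[\S7, Proposition 4.1]{Qu}, whose proof is the same for modules over a coherent algebra, the pull-back $K(\DD_S)\to K(\Lambda_S)$ is an equivalence. For every $\sigma\in J(F)$, the composite $K(\DD)\to K(\Lambda)\to K(A)$ is restriction to the generic point.

\begin{lemma}\label{lift}
Let $j=0$ or $1$. Then

i) $\Phi_j(\DD)\to\Phi_j(A)$ is surjective;

ii) $\Phi_j(\Lambda/I)=0$.
\end{lemma}

\begin{proof}
Filter the coherent $\DD_S$-modules by the dimension of their support. By localization and d\'evissage \cite[\S\S5, 7]{Qu}, $K(\DD_S)$ has a finite filtration whose quotients are direct sums of spectra $K(B)$. Here each $B$ is a division algebra, finite over the residue field of a point in the support of $\DD_S$.

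For $S=\emptyset$ the generic point contributes $K(A)$. The centres of the other algebras $B$ have dimension at most $2$ over $T$. By Lemmas \ref{dim} and \ref{low}, $\Phi_{-1}$, $\Phi_0$ and $\Phi_1$ vanish on these algebras, and hence on the fibre of $K(\DD)\to K(A)$. This proves i).

In the same way, $\Phi_0(\Lambda_S)=\Phi_1(\Lambda_S)=0$ if $|S|=1$. If $|S|\geq2$, the support of $\DD_S$ has dimension at most $1$, so $\Phi_i(\Lambda_S)=0$ for all $i\geq0$.

On $\Z[1/\ell]$-algebras, $K$-theory modulo $\ell$ satisfies excision \cite{We}. So $\Phi K$ has a Mayer--Vietoris sequence for the quotients of $\Lambda$ by $I'\cap I''$, $I'$, $I''$ and $I'+I''$, for any two-sided ideals $I'$ and $I''$. The ideals of the $\YY_i$ generate a distributive lattice, and by the exactness of $\pi_*$ so do the ideals $\ker(\Lambda\to\Lambda_{\{i\}})$. By induction on the number of components, $\Phi K(\Lambda/I)$ is the homotopy limit of the $\Phi K(\Lambda_S)$ over the nonempty sets $S$. Hence $\Phi_j(\Lambda/I)$ has a finite filtration by subquotients of the groups $\Phi_{j+|S|-1}(\Lambda_S)$. All these groups vanish.
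\end{proof}

\begin{prop}\label{congr}
Let $x\in SK_1(A)$. There exist an integer $\nu$ prime to $\ell$ and a matrix $g\in GL_N(\Lambda)$ such that

i) $g\equiv1\bmod I$;

ii) the class of $g(\sigma)$ in $K_1(A)$ is $x^\nu$ for every $\sigma\in J(F)$.
\end{prop}

\begin{proof}
By Lemmas \ref{three} and \ref{lift}, $x$ comes from an element of $\Phi_1(\DD)$, and this element maps to zero in $\Phi_1(\Lambda/I)$. So, for some $\nu$ prime to $\ell$, there is an element of $K_1(\DD)$ which restricts to $x^\nu$ and is trivial in $K_1(\Lambda/I)$. Represent its image in $K_1(\Lambda)$ by a matrix. After stabilization, this matrix is a product of elementary matrices modulo $I$. Lifting these to $\Lambda$ and dividing by them gives $g$.
\end{proof}

\begin{prop}\label{congr2}
Let $\lambda\in F^*$ with $(\lambda)\cup[A]=0$. There exist $c_1,c_2\in I_0$ such that
$$\lambda\in\frac{1+c_1(\sigma)}{1+c_2(\sigma)}\,\Nrd(A^*)$$
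for every $\sigma\in J(F)$ at which $1+c_1$ and $1+c_2$ do not vanish.
\end{prop}

\begin{proof}
By Lemmas \ref{three} and \ref{lift}, $[\lambda]\otimes\frac1d$ is the restriction of an element $y\in K_1(\DD;\QZ)$ which is trivial in $K_1(\Lambda/I;\QZ)$. So the image of $y$ over $\Lambda$ comes from the relative group $K_1(\Lambda,I;\QZ)$.

Let a prime denote localization at $1+I_0$. By property ii), $I'$ lies in the Jacobson radical of $\Lambda'$. Hence $K_0(\Lambda',I')=0$ and $K_1(\Lambda',I';\QZ)=K_1(\Lambda',I')\otimes\QZ$. Thus
\begin{equation}\label{yg}
y=[g]\otimes\tfrac1q\quad\text{in }K_1(\Lambda';\QZ),
\end{equation}
where $q$ is a power of $\ell$ and $g\in GL_N(\Lambda')$ is congruent to $1$ modulo $I'$.

Restrict \eqref{yg} to the function field $F(J)$ of $J$ and apply the reduced norm. We get $\Nrd(g)\otimes\frac1q=\lambda^d\otimes\frac1d=0$ in $F(J)^*\otimes\QZ$. Every root of unity in $F(J)$ is a $q$-th power, so $\Nrd(g)=f^q$ for some $f\in F(J)^*$. Since $O'$ is normal and $\Nrd(g)\in1+I_0'$, the function $f$ is a unit of $O'$, and it is a $q$-th root of unity modulo $I_0'$. As $\Spec O'/I_0'$ is connected, we may multiply $f$ by an element of $\mu_q(T)$ and assume that $f\in1+I_0'$.

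Write $f=(1+c_1)/(1+c_2)$ with $c_1,c_2\in I_0$. Multiplying numerator and denominator by an element of $1+I_0$, we may assume that $g$ is invertible over $\Lambda[1/(1+c_2)]$ and that \eqref{yg} holds over this ring. Evaluating at $\sigma$ gives $[\lambda]\otimes\frac1d=[g(\sigma)]\otimes\frac1q$ in $K_1(A)\otimes\QZ$. So the difference of these two elements, taken in $K_1(A)\otimes\Q$, comes from $K_1(A)_{(\ell)}$. Applying the reduced norm, we see that a power of $\lambda/f(\sigma)$ with exponent prime to $\ell$ is a reduced norm times a root of unity. Roots of unity in $F$ are $d$-th powers, and $F^*/\Nrd(A^*)$ is killed by $d$. Hence $\lambda/f(\sigma)\in\Nrd(A^*)$.
\end{proof}

\section{Choice of a section}\label{sec5}

We call a $T$-algebra \emph{admissible} if it is the henselization of a polynomial ring over $T$ at a closed point of the closed fibre. Admissible algebras are excellent and strictly henselian, and $T$ itself is admissible.

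\begin{defn}
A finite family $\gamma_1,\dots,\gamma_h\in F$ is \emph{small} if the following holds for every admissible $T'$ and all $u_1,\dots,u_h\in T'$: the algebra $A$ is split by the residue field of every prime ideal of $F\otimes_TT'$ containing $1+\sum_iu_i\gamma_i$.
\end{defn}

The aim of this section is to choose $\sigma$ so that given elements of $I_0$ have small values at $\sigma$. We first give a splitting criterion, adapted from \cite[\S3]{Gr}.

\begin{lemma}\label{split}
Let $T'$ be admissible and let $Z$ be a normal integral scheme, proper over $T'$, whose closed fibre $Z_0$ has dimension at most $1$. Let $E$ be the function field of $Z$ and $H\subset E^*$ a finitely generated subgroup. Suppose that

i) $H\subset\OO_{Z,z}^*E^{*n^2}$ for every non-closed point $z$ of $Z_0$;

ii) for every closed point $z$ of $Z_0$, the image of $H$ in $E_z^*/E_z^{*n^2}$ is cyclic, where $E_z$ is the field of fractions of the henselization $\OO^h_{Z,z}$.

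\noindent Then $(a,b)_n$ is split over $E$ for all $a,b\in H$.
\end{lemma}

\begin{proof}
Identify $\mu_{n^2}$ with $\Z/n^2$. Let $U$ be the open set of points $z\in Z$ with $H\subset\OO_{Z,z}^*E^{*n^2}$. Since $U$ is normal, the Kummer classes of the elements of $H$ extend uniquely to $H^1(U,\Z/n^2)$. Reducing modulo $n$ and taking the cup product, we extend $(a,b)_n$ to a class $\alpha\in H^2(U,\Z/n)$.

By i), the complement $Y=Z\setminus U$ meets $Z_0$ in finitely many closed points. So $Y$ is finite over $T'$, and is a disjoint union of henselian local schemes, one for each $z\in Y\cap Z_0$. By excision, $H^3_Y(Z,\Z/n)$ is the direct sum of the corresponding groups for the schemes $\Spec\OO^h_{Z,z}$. Hence $\alpha$ extends to $Z$ if it vanishes on each $U_z=U\times_Z\Spec\OO^h_{Z,z}$.

The scheme $U_z$ is normal and integral with function field $E_z$. By ii), the image of $H$ in $H^1(U_z,\Z/n^2)$ is generated by one class $\chi$. So $\alpha|_{U_z}$ is a multiple of $\bar\chi\cup\bar\chi$, where $\bar\chi$ is the reduction of $\chi$ modulo $n$. This product is pulled back from the group cohomology $H^2(\Z/n^2,\Z/n)$, where it is $\binom{n^2}{2}$ times a generator. It is therefore zero, and $\alpha$ extends to $H^2(Z,\mu_n)$.

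By proper base change, $H^2(Z,\mu_n)=H^2(Z_0,\mu_n)=\Pic(Z_0)/n$. The map $\Pic(Z)\to\Pic(Z_0)$ is surjective \cite[21.9.12]{EGA}. So the extended class is the class of a line bundle, and it vanishes over $E$.
\end{proof}

\begin{prop}\label{section}
Let $c_1,\dots,c_h\in I_0$. There exists $\sigma\in J(F)$ such that the family $c_1(\sigma),\dots,c_h(\sigma)$ is small.
\end{prop}

\begin{proof}
Let $X_2\subset X_0$ be the set of points of $X_0$ lying on at least two components of $\Delta$, and $X_3$ the set of those lying on three. Then $\dim X_2\leq1$ and $X_3$ is finite. Let $\LL$ be a very ample line bundle on $\XX$ such that $\LL(-\Delta)$ is generated by global sections. As $k$ is infinite, each of these two bundles has a section which generates it at any given finite set of points of $X_0$.

Choose $\varphi\in H^0(\XX,\LL(-\Delta))$ and $\xi'\in H^0(\XX,\LL)$ which generate these bundles at the generic points of $X_0$ and of $X_2$. Let $V\subset\XX$ be the open set where both are generators. Then $\dim(X_0\setminus V)\leq1$ and $X_2\setminus V$ is finite. Choose $\xi\in H^0(\XX,\LL)$ which is nonzero at the generic points of $X_0$, $X_2$ and $X_0\setminus V$, and at the points of $X_3$ and $X_2\setminus V$. The set $C=X_0\cap\{\xi=0\}$ has the following properties:

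\smallskip
(C1) $\dim C\leq1$ and $C\cap X_3=\emptyset$;

(C2) every non-closed point of $C$ lies in $V$ and not in $X_2$;

(C3) $C\cap X_2\subset V$.

\smallskip
The open sets $\{\xi\neq0\}$ and $\{\xi'\neq0\}$ are affine, so $J$ has sections $\sigma_0$ and $\sigma_1$ over them. Cover $\XX$ by finitely many affine open sets on which $\LL$ and the torsor $J$ are trivial and $\Delta$ has an equation $r$. On each of them we regard $\xi$ and $\xi'$ as functions, and sections of $J$ as vectors. There are integers $\mu,\delta\geq1$ such that, on each of these sets, $\xi^\mu\sigma_0$ and $\xi'^\mu\sigma_1$ are regular, and each $c_i$ is $r$ times a polynomial of degree at most $\delta$ with regular coefficients. Let $M>\mu\delta$ be a multiple of $n^2$, and put
$$w=\frac{\varphi\,\xi'^{M-1}}{\xi^M}\in F^*,\qquad\sigma=\frac1{1+w}\,\sigma_0+\frac w{1+w}\,\sigma_1,\qquad\gamma_i=c_i(\sigma).$$
Here $w\neq-1$, since $w$ vanishes at the generic points of $X_0$. The formula for $\sigma$ is an affine combination, so it defines an element of $J(F)$.

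\smallskip
\emph{Claim.} Let $v$ be a valuation of an extension of $F$ whose ring dominates $\OO_{\XX,P}$, where $P\in X_0$. Suppose that $P\notin C$, or that $P\in C\cap V$ and $v(w)\neq0$. Then $v(\gamma_i)>0$ for all $i$.

\smallskip
Since $X_0\subset\Delta$, we have $v(r)>0$. If $P\notin C$, then $w$ vanishes at $P$, and $\sigma_0$ and $w\sigma_1$ are regular at $P$. So $\sigma$ is regular at $P$ and $v(\gamma_i)\geq v(r)>0$.

Let $P\in C\cap V$ and $v(w)\neq0$. Then $v(w)=v(r)-Mv(\xi)$, and the coordinates of $w\sigma_1/(1+w)$ have nonnegative valuation. Let $y$ be a coordinate of $\sigma_0/(1+w)$. If $v(w)>0$, then
$$Mv(y)\geq-\mu Mv(\xi)\geq-\mu v(r).$$
If $v(w)<0$, then $v(y)\geq-\mu v(\xi)-v(w)=(M-\mu)v(\xi)-v(r)$, so
$$Mv(y)\geq(M-\mu)v(r)-Mv(r)=-\mu v(r).$$
In both cases $Mv(\gamma_i)\geq(M-\mu\delta)v(r)>0$. This proves the claim.

\smallskip
Now let $T'$ be admissible, let $u_i\in T'$, and let $E$ be the residue field of a prime of $F\otimes_TT'$ containing $1+\sum u_i\gamma_i$. This prime is a point of $\XX\times_TT'$. Let $Z$ be the normalization of its closure. Then $Z$ is proper over $T'$ with function field $E$, and its closed fibre $Z_0$ is finite over $X_0$.

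Let $z\in Z_0$ have image $P\in X_0$, and let $v$ be a valuation of $E$ whose ring dominates $\OO_{Z,z}$. We have $v(u_i)\geq0$ and $\sum u_i\gamma_i=-1$ in $E$, so $v(\gamma_i)\leq0$ for some $i$. By the claim, $P\in C$. Hence $\dim Z_0\leq1$. If moreover $P\in V$, the claim gives $v(w)=0$. This holds for every such $v$, and $\OO_{Z,z}$ is normal, so $w$ is a unit at $z$. As $n^2$ divides $M$, we conclude that
\begin{equation}\label{root}
r\in\OO_{Z,z}^*E^{*n^2}\qquad\text{if }P\in V.
\end{equation}

Let $H\subset E^*$ be generated by the $a_j$ and $b_j$. Each element of $H$ is a unit at $P$ times a monomial in the equations of the components of $\Delta$ through $P$. If $z$ is not closed, then by (C2) there is one such component and \eqref{root} applies. So condition i) of Lemma \ref{split} holds.

Let $z$ be closed. Then the units of $\OO^h_{Z,z}$ are $n^2$-th powers. If one component of $\Delta$ passes through $P$, the image of $H$ in $E_z^*/E_z^{*n^2}$ lies in the subgroup generated by $r$. Otherwise, by (C1) and (C3), there are two components, with equations $r_1$ and $r_2$, and $P\in V$. By \eqref{root}, $r_1r_2\in E_z^{*n^2}$, so the image of $H$ lies in the subgroup generated by $r_1$. Thus condition ii) holds. By Lemma \ref{split}, $E$ splits $A$.
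\end{proof}

\section{Rigidity}\label{sec6}

The next lemma is the geometric part of the rigidity theorems of \cite{Ga} and \cite[\S4]{SV}. We include the proof, since our curves need not have good compactifications.

\begin{lemma}\label{divisible}
Let $T'$ be admissible and $W$ a smooth quasi-projective $T'$-scheme of relative dimension $1$. Let $w_0,w_1\in W(T')$ meet the same connected component of the closed fibre. Let $T'\to K$ be a homomorphism to a field. Then, on the regular completion of $W_K$,
$$w_1-w_0=nz+\divi(\phi),$$
where $z$ is a divisor on $W_K$ and $\phi$ takes the value $1$ at all points outside $W_K$. The divisor $z$ can be chosen to avoid any given finite set of closed points.
\end{lemma}

\begin{proof}
Let $j:W\to\overline W$ be an open immersion into a projective $T'$-scheme, with complement $i:Y\to\overline W$. The sections $w_0,w_1$ are Cartier divisors on $\overline W$ disjoint from $Y$. So they define classes in $\Pic(\overline W,Y)=H^1(\overline W,\mathscr G)$, where $\mathscr G=\ker(\mathbb G_m\to i_*\mathbb G_m)$. On the \'etale site, the $n$-th power map of $\mathscr G$ is surjective with kernel $j_!\mu_n$. With proper base change, this gives
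$$\Pic(\overline W,Y)/n\hookrightarrow H^2(\overline W,j_!\mu_n)=H^2_c(W_0,\mu_n),$$
where $W_0$ is the closed fibre of $W$. The last group has one summand $\Z/n$ for each connected component of $W_0$, and the class of a divisor is given by its degrees. So $w_1-w_0$ is divisible by $n$ in $\Pic(\overline W,Y)$. Pull this relation back to the regular completion of $W_K$. There every class in the relative Picard group is represented by a divisor on $W_K$ avoiding a given finite set.
\end{proof}

\begin{lemma}\label{constant}
Let $W$ be a smooth affine $T$-scheme of relative dimension $1$ or $2$, and let $c\in\KK(W_F)$ have reduced norm $1$. For $w\in W(T)$, the value $c(w)\in SK_1(A)$ depends only on the connected component of $W_k$ met by $w$.
\end{lemma}

\begin{proof}
Let $w_0,w_1$ meet the same component. Suppose first that $W$ is smooth and quasi-projective of relative dimension $1$. Write $w_1-w_0=nz+\divi(\phi)$ on $W_F$ as in Lemma \ref{divisible}. By \eqref{recip}, $c(w_1)/c(w_0)$ is an $n$-th power in $SK_1(A)$, hence trivial.

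Let the relative dimension be $2$. Comparing with a third section if necessary, we may assume that $w_0$ and $w_1$ have different reductions, so that they are disjoint. By Bertini's theorem \cite{KA}, some function on $W_k$ cuts out on the given component a smooth connected curve through both reductions. Lift it to a function on $W$ vanishing on $w_0$ and $w_1$. The open part of its zero scheme which is smooth of relative dimension $1$ over $T$ contains this curve and both sections. The first case applies to it.
\end{proof}

\begin{prop}\label{norm}
Let $\gamma_1,\dots,\gamma_h$ be a small family, $T'$ an admissible algebra and $u_1,\dots,u_h\in T'$. Let $K$ be a residue field of $F\otimes_TT'$ in which $f=1+\sum u_i\gamma_i$ is nonzero. Then $f$ is a reduced norm from $A\otimes_FK$.
\end{prop}

\begin{proof}
We may assume that $f\neq1$ in $K$. Put $p(t)=1+t(f-1)\in K[t]$. For $\epsilon=0,1$, let $T_\epsilon$ be the henselization of $T'[t]$ at the point $t=\epsilon$ of the closed fibre; it is admissible. The $K$-algebra $(K\otimes_{T'}T_\epsilon)/(p)$ is noetherian and ind-\'etale, hence a finite (possibly empty) product of fields. These are residue fields of $F\otimes_TT_\epsilon$ in which $1+\sum tu_i\gamma_i$ vanishes, so they split $A$. By a limit argument, there is an affine \'etale $\A^1_{T'}$-scheme $W_\epsilon$, with a section $w_\epsilon$ over $t=\epsilon$, such that $A$ is split at every zero of $p$ on $(W_\epsilon)_K$.

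The component of the closed fibre of $W_\epsilon$ met by $w_\epsilon$ has dense open image in the affine line. Choose $t_1\in T'$ whose reduction lies in both images and such that $p(t_1)\neq0$. This is possible because the residue field of $T'$ is infinite, and elements with distinct reductions have distinct images in $K$. Since $T'$ is strictly henselian, $t_1$ lifts to a section $w'_\epsilon$ of $W_\epsilon$ meeting the same component as $w_\epsilon$.

By Lemma \ref{divisible}, $w'_\epsilon-w_\epsilon=nz+\divi(\phi)$, with $z$ avoiding the zeros of $p$. Weil reciprocity gives
$$\frac{p(t_1)}{p(\epsilon)}=p(z)^n\prod_PN_{K(P)/K}\big(\phi(P)\big)^{\ord_Pp},$$
where $P$ runs over the zeros of $p$ on $(W_\epsilon)_K$. The right side is an $n$-th power times norms from splitting fields, so it is a reduced norm. Taking $\epsilon=0$ and $\epsilon=1$, we see that $f=p(1)/p(0)$ is a reduced norm.
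\end{proof}

\begin{prop}\label{comm}
Let $g\in GL_N(A)$ have reduced norm $1$, and write
$$\Nrd(1+s(g-1))=1+\gamma_1s+\dots+\gamma_hs^h.$$
If the family $\gamma_1,\dots,\gamma_h$ is small, then $g$ is trivial in $K_1(A)$.
\end{prop}

\begin{proof}
Let $s,u$ be the coordinates of $\A^2_T$ and put $f=1+\sum us^i\gamma_i\in F[s,u]$. Then $f=1$ on the lines $u=0$, $s=0$ and $s=1$. On the line $u=1$ we have $f=\Nrd(1+s(g-1))$.

Let $T'$ be the henselization of $\A^2_T$ at a closed point of $\A^2_k$. The ring $F(s,u)\otimes_{T[s,u]}T'$ is a finite product of residue fields of $F\otimes_TT'$. By Proposition \ref{norm}, $f$ is a reduced norm over it. By a limit argument and quasi-compactness, there are finitely many affine \'etale $\A^2_T$-schemes $W_i$, whose closed fibres cover $\A^2_k$, and elements $y_i\in K_1(A\otimes F(W_{i,F}))$ with $\Nrd(y_i)=f$. By \eqref{gersten}, $y_i\in\KK(W_{i,F}\setminus\{f=0\})$.

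Let $W_{ij}=W_i\times_{\A^2_T}W_j$. The element $y_i/y_j$ has reduced norm $1$, so it lies in $\KK(W_{ij,F})$. Every connected component of the closed fibre of a smooth $T$-scheme is met by a section. So, by Lemma \ref{constant}, the values of $y_i/y_j$ at sections define a locally constant function $\theta_{ij}:W_{ij,k}\to SK_1(A)$. Evaluating at sections of the triple fibre products shows that $(\theta_{ij})$ is a \v Cech cocycle. The group $SK_1(A)$ is killed by $n$, so $H^1_{\text{\'et}}(\A^2_k,SK_1(A))=0$. Hence $\theta_{ij}=\theta_i/\theta_j$ for some locally constant functions $\theta_i:W_{i,k}\to SK_1(A)$.

Let $a\in\A^2(T)$ with $f(a)\neq0$. Lift $a$ to a section $w$ of some $W_i$, with reduction $\bar w$, and put
$$Y(a)=y_i(w)\,\theta_i(\bar w)^{-1}\in K_1(A).$$
By the choice of the $\theta_i$, this does not depend on $i$ or $w$.

Let $L\subset\A^2_T$ be one of the four lines above. Put $b=1+s(g-1)$ if $L$ is the line $u=1$, and $b=1$ otherwise. The restriction of $y_i$ to the curve $(W_i\times_{\A^2_T}L)_F$, divided by $[b]$, has reduced norm $1$. Apply Lemma \ref{constant} to it. We find that $Y(a)/[b(a)]$ takes a single value on those $a\in L(T)$ with $f(a)\neq0$ whose reduction lies in the image of a given component of $(W_i\times_{\A^2_T}L)_k$. These images are nonempty open subsets covering $L_k$, and any two of them share infinitely many rational points. As $f$ has finitely many zeros on $L(T)$, the function $Y(a)/[b(a)]$ is constant on $\{a\in L(T):f(a)\neq0\}$.

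The lines $s=0$, $u=0$ and $s=1$ give $Y(0,1)=Y(0,0)=Y(1,0)=Y(1,1)$. The line $u=1$ gives $Y(0,1)=Y(1,1)/[g]$. Hence $[g]=1$.
\end{proof}

\section{The main theorem}\label{sec7}

\begin{theorem}\label{main}
Let $T$ be an excellent strictly henselian local domain which is not a field. Let $F$ be a finitely generated extension of the field of fractions of $T$, of transcendence degree $3-\dim T$. Let $A$ be a central simple $F$-algebra whose index $n$ is invertible in $T$. Then

i) $SK_1(A)$ is trivial;

ii) $\lambda\in F^*$ is a reduced norm from $A$ if and only if $(\lambda)\cup[A]=0$ in $H^3(F,\mu_n^{\otimes2})$.
\end{theorem}

\begin{proof}
A reduced norm is a product of norms from splitting fields, so the condition in ii) is necessary by the projection formula. For the other assertions, we may assume that $n$ is a power of a prime $\ell$, and we may replace $F$ by a finite extension of degree prime to $\ell$. By Lemma \ref{model}, we are then in the situation of Sections \ref{sec4}--\ref{sec6}. We may also assume that $A$ is not split.

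Let $x\in SK_1(A)$, and choose $\nu$ and $g$ as in Proposition \ref{congr}. Then $\Nrd(1+s(g-1))=1+\sum c_is^i$ with $c_i\in I_0$. By Proposition \ref{section}, there is $\sigma\in J(F)$ for which the family $(c_i(\sigma))$ is small. The matrix $g(\sigma)$ represents $x^\nu$, so it has reduced norm $1$. By Proposition \ref{comm}, $x^\nu=1$. Since $\nu$ is prime to $\ell$, we get $x=1$.

Let $(\lambda)\cup[A]=0$, and choose $c_1,c_2$ as in Proposition \ref{congr2}. By Proposition \ref{section}, there is $\sigma\in J(F)$ for which the family $c_1(\sigma),c_2(\sigma)$ is small. Since $A$ is not split, the definition of a small family with $T'=T$ shows that $1+c_1(\sigma)$ and $1+c_2(\sigma)$ are nonzero. By Proposition \ref{norm} with $T'=T$, both are reduced norms. By Proposition \ref{congr2}, so is $\lambda$.
\end{proof}

\begin{cor}\label{unitary}
Let $F$ and $A$ be as in Theorem \ref{main}.

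i) The group $SL_1(A)$ has a single $R$-equivalence class over $F$. For $m\geq2$, the Whitehead group of $SL_m(A)$ over $F$ is trivial.

ii) If $\tau$ is a unitary involution on $A$, then $SK_1U(A,\tau)$ is killed by $2$. It is trivial if the index of $A$ is odd.
\end{cor}

\begin{proof}
The groups in i) are isomorphic to $SK_1(A)$ (cf.\ \cite{Gi}). For ii), we may assume that $A$ is a division algebra of degree $n$. By Theorem \ref{main} and \cite[Proposition 17.26]{KMRT}, every element of reduced norm $1$ lies in $[A^*,A^*]\subset\Sigma_\tau$. Let $a\in\Sigma'_\tau$. The elements $a\tau(a)^{-1}$ and $a^n\Nrd(a)^{-1}$ have reduced norm $1$, while $\tau(a)a$ and $\Nrd(a)$ are fixed by $\tau$. Hence $a^2$ and $a^n$ lie in $\Sigma_\tau$.
\end{proof}

\begin{thebibliography}{KMRT}

\bibitem[An]{An} B. Antieau, \emph{\v Cech approximation to the Brown--Gersten spectral sequence}, Homology Homotopy Appl. \textbf{13} (2011), 319--348.

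\bibitem[BM]{BM} S. Baek and A. Merkurjev, \emph{Suslin's conjecture on the group $SK_1$ of a central simple algebra}, arXiv:2612.28954.

\bibitem[Bh]{Bh} N. Bhaskhar, \emph{Reduced Whitehead groups of prime exponent algebras over $p$-adic curves}, Doc. Math. \textbf{26} (2021), 337--413.

\bibitem[Bo]{Bo} A. K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology \textbf{18} (1979), 257--281.

\bibitem[CI]{CI} D. Chan and C. Ingalls, \emph{Non-commutative coordinate rings and stacks}, Proc. London Math. Soc. \textbf{88} (2004), 63--88.

\bibitem[CM]{CM} D. Clausen and A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. \textbf{225} (2021), 981--1076.

\bibitem[COP]{COP} J.-L. Colliot-Th\'el\`ene, M. Ojanguren and R. Parimala, \emph{Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes}, Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002, 185--217.

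\bibitem[dJ]{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. \textbf{123} (2004), 71--94.

\bibitem[Dr]{Dr} P. K. Draxl, \emph{Skew Fields}, Cambridge University Press, 1983.

\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES \textbf{24} (1965) and \textbf{32} (1967).

\bibitem[Ga]{Ga} O. Gabber, \emph{$K$-theory of Henselian local rings and Henselian pairs}, Contemp. Math. \textbf{126} (1992), 59--70.

\bibitem[Gi]{Gi} P. Gille, \emph{Le probl\`eme de Kneser--Tits}, Ast\'erisque \textbf{326} (2009), 39--81.

\bibitem[Gr]{Gr} A. Grothendieck, \emph{Le groupe de Brauer III}, Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 88--188.

\bibitem[HHK]{HHK} D. Harbater, J. Hartmann and D. Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. \textbf{178} (2009), 231--263.

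\bibitem[ILO]{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem[Jo]{Jo} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. \textbf{341} (1973), 293--316.

\bibitem[KA]{KA} S. Kleiman and A. Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979), 775--790.

\bibitem[KL]{KL} B. Kahn and M. Levine, \emph{Motives of Azumaya algebras}, J. Inst. Math. Jussieu \textbf{9} (2010), 481--599.

\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The Book of Involutions}, Amer. Math. Soc., 1998.

\bibitem[Ma]{Ma} H. Matsukawa, \emph{Twisted $K$-theory and reduced norms over global and higher local fields}, arXiv:2611.29825.

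\bibitem[Me]{Me} A. Merkurjev, \emph{Invariants of algebraic groups}, J. Reine Angew. Math. \textbf{508} (1999), 127--156.

\bibitem[MS]{MS} A. Merkurjev and A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1011--1046.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, second edition, Springer, 2008.

\bibitem[Pei]{Pei} Z. Pei, \emph{Reduced unitary Whitehead groups over function fields of $p$-adic curves}, arXiv:2604.06617.

\bibitem[Pl]{Pl} V. P. Platonov, \emph{The Tannaka--Artin problem and reduced $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976), 227--261.

\bibitem[PPS]{PPS} R. Parimala, R. Preeti and V. Suresh, \emph{Local-global principle for reduced norms over function fields of $p$-adic curves}, Compos. Math. \textbf{154} (2018), 410--458.

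\bibitem[PS]{PS} I. Panin and A. Suslin, \emph{On a conjecture of Grothendieck concerning Azumaya algebras}, St. Petersburg Math. J. \textbf{9} (1998), 851--858.

\bibitem[Qu]{Qu} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. \textbf{341} (1973), 85--147.

\bibitem[R\O]{RO} A. Rosenschon and P. A. {\O}stv{\ae}r, \emph{Descent for $K$-theories}, J. Pure Appl. Algebra \textbf{206} (2006), 141--152.

\bibitem[Sa]{Sa} D. Saltman, \emph{Division algebras over $p$-adic curves}, J. Ramanujan Math. Soc. \textbf{12} (1997), 25--47.

\bibitem[So]{So} A. Soman, \emph{On triviality of the reduced Whitehead group over Henselian fields}, Arch. Math. \textbf{113} (2019), 237--245.

\bibitem[Su83]{Su83} A. Suslin, \emph{On the $K$-theory of algebraically closed fields}, Invent. Math. \textbf{73} (1983), 241--245.

\bibitem[Su85]{Su85} A. Suslin, \emph{Algebraic $K$-theory and the norm residue homomorphism}, J. Soviet Math. \textbf{30} (1985), 2556--2611.

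\bibitem[Su91]{Su91} A. Suslin, \emph{$SK_1$ of division algebras and Galois cohomology}, Adv. Soviet Math. \textbf{4} (1991), 75--99.

\bibitem[SV]{SV} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. \textbf{123} (1996), 61--94.

\bibitem[Te]{Te} M. Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. \textbf{186} (2017), 97--126.

\bibitem[Th]{Th} R. W. Thomason, \emph{Algebraic $K$-theory and \'etale cohomology}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 437--552.

\bibitem[Wa]{Wa} S. Wang, \emph{On the commutator group of a simple algebra}, Amer. J. Math. \textbf{72} (1950), 323--334.

\bibitem[We]{We} C. Weibel, \emph{Homotopy algebraic $K$-theory}, Contemp. Math. \textbf{83} (1989), 461--488.

\bibitem[Ya]{Ya} V. I. Yanchevski\u{\i}, \emph{Commutants of simple algebras with a surjective reduced norm}, Dokl. Akad. Nauk SSSR \textbf{221} (1975), 1056--1058.

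\end{thebibliography}

\end{document}
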